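\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\fX}{\mathfrak X}
\newcommand{\gS}{\mathfrak S}
\newcommand{\Prism}{\mathbf\Delta}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\bAinf}{\mathbb A_{\mathrm{inf}}}
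\newcommand{\ctimes}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{Torsion in $p$-adic cohomology for singular models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bhatt, Morrow and Scholze bounded the torsion in the \'etale cohomology of a $p$-adic variety with good reduction by the torsion in the crystalline cohomology of its reduction. We show that their inequality holds for every proper flat model, however singular. The crystalline torsion of a singular scheme is often infinite, so we also prove a finite form of the inequality for regular models, in terms of truncated derived de~Rham cohomology. Here the special fibre may be non-reduced, and there is no restriction on the degree or on the ramification.

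The finite form is proved by counting points. We compare Tate's Euler characteristic formula for Galois cohomology with an Euler characteristic formula for the Nygaard filtration, using the theorem of Bhatt--Mathew on syntomic cohomology of regular schemes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Suppose that a variety in characteristic $0$ is reduced modulo $p$, and that the reduction is singular. Does the special fibre still control the $p$-torsion in the cohomology of the variety?

\subsection{Background}

Let $K$ be a complete discretely valued extension of $\Q_p$ with perfect residue field $k$ and absolute ramification index $e$. Put $W=W(k)$, and let $C$ be a completed algebraic closure of $K$. Throughout, $\fX$ is a proper flat formal scheme over $\cO_K$, with rigid-analytic generic fibre $X$.

For smooth $\fX$, Bhatt, Morrow and Scholze, \cite[Theorem 1.1 (ii)]{BMS}, proved that
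\begin{equation}\label{eq:BMS}
\length_W\big(H^i_\crys(\fX_k/W)_\tor/p^n\big)\ \geq\ \length_{\Z_p}\big(H^i_\et(X_C,\Z_p)_\tor/p^n\big)
\end{equation}
for all $i$ and $n$, and deduced that
\begin{equation}\label{eq:BMSmodp}
\dim_k H^i_{\mathrm{dR}}(\fX_k)\ \geq\ \dim_{\F_p}H^i_\et(X_C,\F_p)\ .
\end{equation}
\v{C}esnavi\v{c}ius and Koshikawa, \cite{CK}, treated semistable $\fX$ using logarithmic cohomology. They also proved a version of \eqref{eq:BMS} for the de~Rham cohomology of $\fX$ over $\cO_K$. The underlying cohomology theory has since been extended to many log smooth models, \cite{KY,DY}, and to smooth stacks, \cite{KP}. For Cohen--Macaulay models, there are rational comparison theorems in low degrees, \cite{GKP}.

The known proofs of \eqref{eq:BMS} and its variants apply semicontinuity to a perfect complex. For a singular model, prismatic cohomology, \cite{BS}, still provides a complex, but it is not perfect. Indeed, ordinary double points already make crystalline cohomology infinitely generated, \cite{BhTors}.

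\subsection{Results}

We first remove the smoothness hypothesis from \eqref{eq:BMS}. Crystalline cohomology is understood in the derived sense. This is the usual crystalline cohomology if $\fX_k$ is a local complete intersection, \cite[Theorem 3.27]{BhdR}, for instance if $\fX$ is regular.

\begin{theorem}\label{ThmA}
Let $\fX$ be any proper flat formal scheme over $\cO_K$. Then the inequality \eqref{eq:BMS} holds for all $i,n\geq 0$.
\end{theorem}

The left side may now be infinite. It is finite for $i\leq c$ if $\fX_k$ is a local complete intersection whose singular locus has codimension $c$ (Proposition~\ref{prop:lci}), but one would like a finite bound in every degree. Our main result gives one when the total space is regular. Write $L\Omega^{\leq m}$ for the quotient of Illusie's ($p$-completed) derived de~Rham complex by the $(m+1)$-st step of its Hodge filtration. It has a finite filtration with graded pieces $\bigwedge^a\LL[-a]$, $0\leq a\leq m$, where $\LL$ is the cotangent complex. In particular, all groups in the next theorem are finitely generated.

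\begin{theorem}\label{ThmB}
Let $\fX$ be a regular proper flat formal scheme over $\cO_K$. Assume that $k$ is finite, or that $\fX$ is the completion of a proper $\cO_K$-scheme.
\begin{enumerate}
\item[(i)] For all $m\geq i\geq 0$ and $n\geq 0$,
\[
\tfrac 1e\length_{\cO_K}\big(H^i(\fX,L\Omega^{\leq m}_{\fX/\cO_K})_\tor/p^n\big)\ \geq\ \length_{\Z_p}\big(H^i_\et(X_C,\Z_p)_\tor/p^n\big)\ .
\]
\item[(ii)] For all $m>i\geq 0$,
\[
\dim_kH^i(\fX_k,L\Omega^{\leq m}_{\fX_k/k})\ \geq\ \dim_{\F_p}H^i_\et(X_C,\F_p)\ .
\]
In particular,
\[
\dim_{\F_p}H^i_\et(X_C,\F_p)\ \leq\ \sum_{a=0}^{i+1}\dim_kH^{i-a}(\fX_k,{\textstyle\bigwedge^a}\LL_{\fX_k/k})\ .
\]
\end{enumerate}
\end{theorem}

For smooth $\fX$ and large $m$, part (ii) is \eqref{eq:BMSmodp}, and part (i) is the de~Rham inequality of \cite{CK}, with the same constants. The bound in (ii) involves only the scheme $\fX_k$, which need not be reduced or have normal crossings. No semistable model is assumed to exist over any extension of $K$. For example, every smooth projective surface over $K$ has a regular model by Cossart--Piltant, \cite{CP}, so Theorem~\ref{ThmB} applies to all such surfaces.

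\begin{remark}
The natural common strengthening would be Theorem~\ref{ThmB} for all proper flat models with smooth generic fibre. We do not know whether it is true; regularity enters in an essential way through Theorem~\ref{thm:BM}. We also do not extend parts (i) and (iii) of \cite[Theorem 1.1]{BMS}. Their part (i) is false for regular models, whose cohomology need not be crystalline.
\end{remark}

\subsection{Strategy of the proofs}

For Theorem~\ref{ThmA}, we represent the prismatic cohomology of $\fX$ by a minimal complex of infinite matrices over $\gS=W[[u]]$. If the crystalline torsion in degree $i$ is finite, then the differential arriving in degree $i$ has finite rank at $u=0$. A Frobenius argument in the style of Berthelot--Ogus, as in \cite[Proposition 13.21]{BMS}, shows that it has the same rank over $\gS$, and one can then compare minors. \'Etale cohomology is now only a direct summand of the \'etale specialization, but this is enough.

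For Theorem~\ref{ThmB}, we know of no perfect complex connecting the two sides. Suppose that $k=\F_{p^f}$ with $f$ large. By Tate's formula, the length of a finite Galois module $V$ can be read off from the order of $H^1(G_K,V)$, which is roughly $p^{ef\length(V)}$. By Bhatt--Mathew, \cite{BM}, these Galois cohomology groups are computed by the syntomic cohomology of a regular model, which is the fibre of a map $\mathrm{can}-\varphi$. This map has the same index as the linear map $\mathrm{can}$, because $\varphi$ contracts the deep steps of the Nygaard filtration; we take this contraction from \cite[\S5]{AMMN}. The index of $\mathrm{can}$ is in turn computed by truncated derived de~Rham cohomology.

An index only gives an alternating sum over all degrees. To obtain an inequality in one degree, we apply the index formula separately to each relative prismatic cohomology group, and once more to its torsion part. The key point is that $H^1$ of the torsion part has order bounded independently of $f$, since it is invisible on the generic fibre. The index formula then bounds $H^0$, and this is exactly the missing term (Proposition~\ref{prop:key}).

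\subsection{Outline}

Section~\ref{sec:examples} contains two illustrations of the theorems. Section~\ref{sec:algebra} collects the commutative algebra, and Section~\ref{sec:recollections} states what we use about prismatic cohomology. The index formula is proved in Section~\ref{sec:euler} and compared with Galois cohomology in Section~\ref{sec:galois}. The theorems are deduced in Section~\ref{sec:proofs}.

We fix a uniformizer $\pi$ with Eisenstein polynomial $E\in W[u]$, and a system $\pi^\flat$ of $p$-power roots of $\pi$ in $C$. The Frobenius of $\gS$ sends $u$ to $u^p$, and $\gS\to\Ainf=W(\cO_C^\flat)$ sends $u$ to $[\pi^\flat]$. We abbreviate length by $\ell$. For a complex $P$, the symbol $P/p^n$ denotes the derived reduction.

\section{Some examples}\label{sec:examples}

We explain why the derived de~Rham complex appears in Theorem~\ref{ThmB}, and give a range of degrees in which the bound of Theorem~\ref{ThmA} is finite.

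\subsection{A ramified point}

Let $\fX=\Spf\cO_L$ with $L/K$ totally ramified of degree $N>1$. Then $\fX$ is regular, $\fX_k=\Spec k[x]/x^N$, and $H^0_\et(X_C,\F_p)$ has dimension $N$. If $N<p$, then $H^0$ of the ordinary de~Rham complex of $\fX_k$ is $k$, so \eqref{eq:BMSmodp} fails as written. On the other hand, $L\Omega^{\leq1}_{\fX_k/k}$ is the complex
\[
k[x]/x^{2N}\xrightarrow{\ d\ }(k[x]/x^N)\,dx\ ,
\]
whose $H^0$ has dimension $N+\lfloor N/p\rfloor$. Thus Theorem~\ref{ThmB} (ii) is an equality here when $N<p$.

\subsection{Local complete intersections}

\begin{proposition}\label{prop:lci}
Let $Y$ be a proper local complete intersection of pure dimension $d$ over $k$, whose singular locus $Z$ has codimension $c$. Then $H^i_\crys(Y/W)_\tor$ has finite length for $i\leq c$.
\end{proposition}

\begin{proof}
The conjugate filtration on $R\Gamma_\crys(Y/W)/p$ is exhaustive, and its graded pieces are Frobenius twists of $R\Gamma(Y,\bigwedge^a\LL_{Y/k})[-a]$. Locally, $\bigwedge^a\LL_{Y/k}[-a]$ is a complex of finite free modules in degrees $\geq0$. For $a>d$ it is supported on $Z$, so it lies in $D^{\geq c}$ because $Y$ is Cohen--Macaulay. Hence $H^{i-1}(R\Gamma_\crys(Y/W)/p)$ is finite-dimensional for $i\leq c$, and so is its quotient $H^i_\crys(Y/W)[p]$. A derived $p$-complete module has no nonzero divisible submodule, so the claim follows.
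\end{proof}

For instance, suppose that $X$ is smooth and that $\fX_k$ is a local complete intersection with isolated singularities. Then Theorem~\ref{ThmA} gives a finite bound for the \'etale torsion in all degrees $\leq d$, and these determine the other degrees by Poincar\'e duality.

\section{Some commutative algebra}\label{sec:algebra}

This section contains one lemma for each of the two theorems.

\subsection{Truncated Euler characteristics}

For a bounded below complex $P$ whose cohomology groups have finite length, put
\[
\sigma_i(P)=\sum_{q<i}(-1)^{i-1-q}\,\ell(H^q(P))\ .
\]
Thus $\ell(H^i(P))=\sigma_i(P)+\sigma_{i+1}(P)$.

\begin{lemma}\label{lem:sigma}
\begin{enumerate}
\item[(i)] For an exact triangle $P'\to P\to P''$, one has $\sigma_i(P)\leq\sigma_i(P')+\sigma_i(P'')$.
\item[(ii)] If $P$ is a perfect complex over $\cO_K$, then
\[
\sigma_i(P/p^n)=\ell(H^i(P)_\tor/p^n)+ne\sum_{q<i}(-1)^{i-1-q}\operatorname{rank}H^q(P)\ .
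\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the difference between the two sides is the length of the image of $H^{i-1}(P'')\to H^i(P')$. Part (ii) follows by summing the identities
\[
\ell(H^q(P/p^n))=ne\operatorname{rank}H^q(P)+\ell(H^q(P)_\tor/p^n)+\ell(H^{q+1}(P)_\tor/p^n)\ .\qedhere
\]
\end{proof}

\subsection{Semicontinuity without finiteness}

Let $S$ be Breuil's ring, the $p$-adic completion of $W[u,\,u^{ea}/a!\ (a\geq1)]$, and let $S_N$ be its image in $W[\frac1p][u]/u^N$. This is a finite flat local $W$-algebra. For a derived $(p,u)$-complete complex $M$ over $\gS$, put
\[
M_W=M\otimes^{\LL}_\gS\gS/u\ ,\qquad M_C=\big((M\ctimes_\gS\Ainf)[\tfrac1u]\big)^\wedge_p\ .
\]
These are complexes over $W$ and $W(C^\flat)$, respectively.

\begin{lemma}\label{lem:semicont}
Let $M$ be bounded above and derived $(p,u)$-complete. Assume that $M\ctimes_{\gS,\varphi^c}S\simeq M_W\ctimes_{W,\varphi^c}S$ for some $c\geq0$. Then for all $i$ and $n$,
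\[
\ell(H^i(M_C)_\tor/p^n)\leq\ell(H^i(M_W)_\tor/p^n)\ .
\]
\end{lemma}

\begin{proof}
Completions of free modules are flat, and they are projective among derived complete modules. By descending induction on the degree and the derived Nakayama lemma, $M$ is therefore represented by a bounded above complex $P$ of completed free $\gS$-modules whose differentials vanish modulo $(p,u)$. The complexes $M_W$ and $M_C$ are computed termwise. Their terms are $p$-torsion-free, and taking coordinates embeds each term into a product of copies of $W$, respectively $W(C^\flat)$, with torsion-free cokernel. Let $d\colon P^{i-1}\to P^i$ be the differential. The groups to be compared are the torsion submodules $T_W$ and $T_C$ of $\coker d_W$ and $\coker d_C$.

We may assume that $T_W/p$ has finite length. Let $I$ be the image of $d_W$, and $\tilde I$ its saturation in $P^i_W$, so that $T_W=\tilde I/I$. By minimality $I\subset p\tilde I$, so $\tilde I/p=T_W/p$. As $\tilde I$ is $p$-adically separated, it is free of some finite rank $\rho$. Thus $d_W$ factors through $W^\rho$.

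For every $N$, the hypothesis gives a quasi-isomorphism $P\ctimes_{\gS,\varphi^c}S_N\to P_W\ctimes_{W,\varphi^c}S_N$. Both differentials vanish modulo the maximal ideal of $S_N$, and this ideal is nilpotent modulo $p$, so the map is an isomorphism of complexes. Hence the minors of $d$ of size $\rho+1$ vanish in every $S_N$. Since $\varphi^c\colon\gS\to\varprojlim_NS_N$ is injective, they vanish in $\gS$.

Choose $\rho$ columns of $d$ whose reductions generate $I$. They define a map $d'\colon\gS^\rho\to P^i$ which has a nonzero minor $D$ of size $\rho$. By Cramer's rule, $D\cdot d$ factors through $d'$. The images of $d'_C$ and $d_C$ thus have the same saturation, and $T_C$ is a quotient of $(\coker d'_C)_\tor$. On the other hand, $T_W=(\coker d'_W)_\tor$. Over either discrete valuation ring, the theory of elementary divisors gives
\[
\ell\big((\coker d')_\tor/p^n\big)=\min_{0\leq b\leq\rho}\big(\delta_b+n(\rho-b)\big)\ ,
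\]
where $\delta_b$ is the least valuation of a minor of $d'$ of size $b$. An element of $\gS$ which is divisible by $p^a$ in $W(C^\flat)$ is divisible by $p^a$ in $\gS$, hence in $W$. So each $\delta_b$ is at least as large over $W$ as over $W(C^\flat)$.
\end{proof}

\section{Recollections on prismatic and syntomic cohomology}\label{sec:recollections}

From here to the end of Section~\ref{sec:galois}, $\fX$ is regular and $k=\F_{p^f}$. Then $X$ is smooth, and $\LL_{\fX/\cO_K}$ is perfect with Tor-amplitude in $[-1,0]$. We fix integers $n,j\geq1$.

\subsection{Descent from the Breuil--Kisin prism}

Let $A_l=W[u_0,\dots,u_l]$ be the \v{C}ech nerve of $W\to W[u]$. This is a cosimplicial $\delta$-ring with $\varphi(u_\nu)=u_\nu^p$, which maps to $\cO_K$ by $u_\nu\mapsto\pi$. We use prismatic cohomology relative to a $\delta$-ring, \cite{AKN}, in its Frobenius-twisted and Nygaard-completed form $\widehat\Prism{}^{(1)}$. Put
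\[
B_l=\widehat\Prism{}^{(1)}_{\cO_K/A_l}\ ,\qquad
M_l^a=R\Gamma\big(\fX,\mathcal N^{\geq a}\widehat\Prism{}^{(1)}_{\fX/A_l}\{j\}\big)/p^n\quad(a\in\Z)\ .
\]
Thus $M_l^a=M_l^0$ for $a\leq0$, and $R\varprojlim_aM_l^a=0$. We write $t\colon M_l^{a+1}\to M_l^a$ for the transition map. The following facts are known.

\begin{enumerate}
\item[(P1)] One has $B_0=\gS$, with the $E$-adic filtration. The element $\varphi(E(u_\nu))$ generates an invertible ideal $J\subset B_l$ which is independent of $\nu$. The associated graded of $B_l$ is the divided power algebra $\cO_K[s]\langle x_1,\dots,x_l\rangle$, with $s$ and the $x_\nu$ in degree $1$. As $l$ varies, these rings form the nerve of an action of the group scheme $\mathbb G_a^\sharp=\Spec\cO_K\langle x\rangle$ on $\Spec\cO_K[s]$. This is the computation of Liu--Wang, \cite[\S\S2, 4]{LW}.

\item[(P2)] Along each vertex map $B_0\to B_l$, the filtered complex $M_l^\bullet$ is the completed filtered base change of $M_0^\bullet$. This is the K\"unneth formula for the theory of \cite{AKN}.

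\item[(P3)] There is a $\varphi$-semilinear cosimplicial filtered map $\varphi_a\colon M_l^a\to J^{a-j}\otimes_{B_l}M_l^0$. Syntomic cohomology satisfies descent along $W\to W[u]$, \cite{AKN}, and is unchanged by Nygaard completion, \cite[\S7.4]{BL}; that is,
\[
R\Gamma_{\mathrm{syn}}(\fX,\Z/p^n(j))\simeq\fib\big(t^j-\varphi_j\colon\Tot M_\bullet^j\to\Tot M_\bullet^0\big)\ .
\]

\item[(P4)] Let $Q^a$ be the cone of $t^a\colon M_0^a\to M_0^0$. After trivializing the twist over $\gS$, there is an exact triangle
\[
Q^{a-1}\xrightarrow{\ E\ }Q^a\longrightarrow R\Gamma(\fX,L\Omega^{\leq a-1}_{\fX/\cO_K})/p^n
\]
for every $a\geq1$, \cite[\S5.2]{BL}.
\end{enumerate}

By (P4) and induction, each $Q^a$ lies in $D^{\geq0}$ and has finite cohomology groups. By completeness and (P2), all $M_l^a$ lie in $D^{\geq0}$.

We will use one consequence of (P1). If $G=\bigoplus_aG^a$ is a graded $\mathbb G_a^\sharp$-equivariant $\cO_K[s]$-module, then the degree $a$ part of its cobar complex is quasi-isomorphic to a two-term complex
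\begin{equation}\label{eq:twoterm}
G^a\longrightarrow G^{a-1}
\end{equation}
in degrees $0$ and $1$. This follows by tensoring $G$ with the resolution $\frac d{dx}\colon\cO_K\langle x\rangle\to\cO_K\langle x\rangle$ of the trivial representation.

\subsection{The theorem of Bhatt--Mathew}

Let
\[
\gamma\colon R\Gamma_{\mathrm{syn}}(\fX,\Z/p^n(j))\to R\Gamma_\et(X,\Z/p^n(j))
\]
be the \'etale comparison map of \cite[\S8.3]{BL}.

\begin{theorem}[{\cite[Theorems 1.8 and 4.15]{BM}}]\label{thm:BM}
The map $\gamma$ is bijective on $H^q$ for $q<j$, and injective on $H^j$.
\end{theorem}

More precisely, the cited theorems show that for a regular $p$-torsion-free ring $R$, the cone of $\Z/p^n(j)(\Spec R)\to R\Gamma_\et(\Spec R[\frac1p],\Z/p^n(j))$ lies in $D^{\geq j}$. If $R$ is $p$-complete, the two sides agree with the cohomology of $\Spf R$ and of its generic fibre. Theorem~\ref{thm:BM} follows by taking the limit over the affine opens of $\fX$.

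\section{An Euler characteristic formula}\label{sec:euler}

We now isolate the structure carried by a single cohomology group of $M_\bullet^\bullet$, and compute its syntomic Euler characteristic. The objects below are a concrete, Nygaard-complete version of the $F$-gauges of \cite{BhGauges}; they are not assumed to be coherent.

\subsection{Gauges}

Let $\cR_l=\bigoplus_{a\in\Z}\mathcal N^{\geq a}B_l/p^n$ be the Rees ring. It contains the element $t$ in degree $-1$, and in degree $0$ each $E(u_\nu)$ is a multiple of $t$. Call a graded $\cR_l$-module $\cS$ \emph{complete} if $t\colon\cS^{a+1}\to\cS^a$ is bijective for $a<0$ and $\varprojlim_a\cS^a=\varprojlim^1_a\cS^a=0$.

Fix a vertex map $B_0\to B_l$, and lift the divided power monomials in (P1) to elements $x^{[w]}\in\mathcal N^{\geq|w|}B_l$, $w\in\mathbb N^l$. They form a basis of $\cR_l/t$ over $\cR_0/t$, with finitely many elements in each degree. So the derived $t$-completed base change of a complete $\cR_0$-module $\cS$ is given by
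\begin{equation}\label{eq:product}
(\cS\ctimes\cR_l)^a=\prod_w\cS^{a-|w|}\,x^{[w]}\ .
\end{equation}
In particular, completed base change is exact.

\begin{definition}
A \emph{gauge} is a cosimplicial graded $\cR_\bullet$-module $\cS=(\cS_l^a)$ with a cosimplicial graded map $\varphi_a\colon\cS_l^a\to J^{a-j}\otimes_{B_l}\cS_l^0$, semilinear over the Frobenius maps $\mathcal N^{\geq a}B_l\to J^a$, such that:
\begin{enumerate}
\item[(i)] each $\cS_l$ is complete;
\item[(ii)] each vertex map induces an isomorphism $\cS_0\ctimes\cR_l\cong\cS_l$;
\item[(iii)] each map $t\colon\cS_0^{a+1}\to\cS_0^a$ has finite kernel and cokernel.
\end{enumerate}
\end{definition}

For every $q$, the groups $\cH^q=(H^q(M_l^a))$ form a gauge. Condition (i) follows from the Milnor sequence, (ii) from (P2) and \eqref{eq:product}, and (iii) from (P4).

For a gauge $\cS$, let $\kappa_a(\cS)$ and $\lambda_a(\cS)$ be the lengths over $W$ of the kernel and cokernel of $t^a\colon\cS_0^a\to\cS_0^0$. Put
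\[
\chi_a(\cS)=\lambda_a(\cS)-\kappa_a(\cS)\ ,\qquad\tau(\cS)=\chi_j(\cS)-\chi_{j-1}(\cS)\ .
\]
Finally, put
\[
Z(\cS)=\fib\big(t^j-\varphi_j\colon\Tot\cS_\bullet^j\to\Tot\cS_\bullet^0\big)\ ,\qquad h^\nu(\cS)=\log_p\#H^\nu(Z(\cS))\ .
\]

\begin{lemma}\label{lem:contract}
There is an integer $a\geq j$, depending only on $p$, $n$ and $j$, such that every gauge $\cS$ has a cosimplicial endomorphism $\psi$ of $\cS_\bullet^a$ with $\varphi_j\,t^{a-j}=t^a\psi$ and $1-\psi$ bijective.
\end{lemma}

\begin{proof}
As $\varphi(E)\equiv E^p$ modulo $p$, we have
\begin{equation}\label{eq:Jdeep}
J^c\subset\mathcal N^{\geq p(c-n+1)}B_l+p^nB_l\ .
\end{equation}
Choose $a\geq j$ with $p(a-j-n+1)\geq a+1$. The graded pieces of $B_l$ are $p$-torsion-free, so for $b\geq a$ we get a cosimplicial map $J^{b-j}\to\mathcal N^{\geq b+1}B_l/p^n$. Composing $\varphi_b$ with the resulting multiplication gives maps $\psi'\colon\cS^b\to\cS^{b+1}$ for $b\geq a$. They commute with $t$ and satisfy $t^{b+1}\psi'=\varphi_jt^{b-j}$. Put $\psi=t\psi'$. By completeness, the series $\sum_{c\geq0}t^c(\psi')^c$ defines an inverse of $1-\psi$.
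\end{proof}

\begin{proposition}\label{prop:euler}
For every gauge $\cS$, the groups $H^\nu(Z(\cS))$ are finite and vanish unless $0\leq\nu\leq2$. Moreover,
\[
h^1(\cS)-h^0(\cS)-h^2(\cS)=f\,\tau(\cS)\ .
\]
\end{proposition}

\begin{proof}
Let $g(b)$ be the length of the cokernel minus the length of the kernel of $t\colon\cS_0^{b+1}\to\cS_0^b$. Then $g(-1)=0$ and $g(j-1)=\tau(\cS)$. Let $G^b$ be the cone of $t\colon\Tot\cS_\bullet^{b+1}\to\Tot\cS_\bullet^b$. By \eqref{eq:product}, the kernel and the cokernel of $t$ on $\cS_\bullet$ are the cobar constructions of graded $\mathbb G_a^\sharp$-equivariant $\cO_K[s]$-modules. By \eqref{eq:twoterm}, $G^b$ therefore has finite cohomology, concentrated in degrees $[-1,1]$, and
\[
\sum_\nu(-1)^\nu\log_p\#H^\nu(G^b)=f\,(g(b)-g(b-1))\ .
\]
Summing over $0\leq b<j$, the cone of $t^j\colon\Tot\cS^j_\bullet\to\Tot\cS^0_\bullet$ has Euler characteristic $f\tau(\cS)$.

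By completeness, $\Tot\cS_\bullet^b$ is the limit of a tower of finite extensions of complexes $G^{b'}$. Their cohomology groups are finite, so there is no $\varprojlim^1$, and $\Tot\cS_\bullet^b\in D^{[0,1]}$. Hence $Z(\cS)\in D^{[0,2]}$.

Finally, Lemma~\ref{lem:contract} gives
\[
(t^j-\varphi_j)\circ t^{a-j}=t^j\circ t^{a-j}\circ(1-\psi)
\]
on $\Tot\cS_\bullet^a$. Here $1-\psi$ is invertible, and the cone of $t^{a-j}$ has finite total cohomology. It follows that the cone of $t^j-\varphi_j$ has finite total cohomology, with the same Euler characteristic as the cone of $t^j$. This cone is $Z(\cS)[1]$.
\end{proof}

\subsection{The torsion part of a gauge}

Call a graded $\cR_l$-module $\cS$ \emph{separated torsion-free} if it has no $J$-torsion and $\bigcap_bt^b\cS^{a+b}=0$ for all $a$. Modulo $p$, the ideal $J$ is generated by a power of $E(u_\nu)$, and $p$ is nilpotent. So such a module has no $E(u_\nu)$-torsion, and $t$ is injective on it. The class of these modules is stable under submodules and products. Thus every graded module has a largest separated torsion-free quotient.

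\begin{lemma}\label{lem:torsion}
Let $\cS$ be a gauge. Let $\cF_l$ be the largest separated torsion-free quotient of $\cS_l$, and $\cT_l$ the kernel of $\cS_l\to\cF_l$. Then $0\to\cT\to\cS\to\cF\to0$ is an exact sequence of gauges, and
\[
-\tau(\cT)\leq\kappa_j(\cS)-\kappa_{j-1}(\cS)\ .
\]
\end{lemma}

\begin{proof}
Restriction of scalars along a cosimplicial structure map preserves separated torsion-free modules, so $\cT$ and $\cF$ are cosimplicial. We have $\varprojlim\cF_l^a=0$ by separatedness, and $\varprojlim^1\cF_l^a=0$ because $\cF_l$ is a quotient of $\cS_l$. Hence $\cF_l$ and $\cT_l$ are complete.

By \eqref{eq:product}, $\cF_0\ctimes\cR_l$ is separated torsion-free, so $\cT_l\subset\cT_0\ctimes\cR_l$. Conversely, every finite sum of elements of the modules $\cT_0\,x^{[w]}$ lies in $\cT_l$. For any $b$, an element of $\cT_0\ctimes\cR_l$ is such a finite sum plus a multiple of $t^b$, so it maps to $0$ in $\cF_l$. This proves condition (ii) for $\cT$ and $\cF$.

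Regard $\bigoplus_aJ^{a-j}\otimes\cF_l^0$ as a graded $\cR_l$-module through Frobenius. It has no $J$-torsion, since $\varphi(J)$ and $J^p$ agree modulo $p$, and it is separated by \eqref{eq:Jdeep}. So the map from $\cS_l$ to this module kills $\cT_l$; that is, the maps $\varphi_a$ preserve $\cT$.

As $t$ is injective on $\cF$, the snake lemma gives condition (iii) for $\cT$ and $\cF$, as well as $\kappa_a(\cT)=\kappa_a(\cS)$. The stated inequality now follows from $\lambda_j(\cT)\geq\lambda_{j-1}(\cT)$.
\end{proof}

\begin{lemma}\label{lem:h0F}
With $\cF$ as in Lemma~\ref{lem:torsion} and $a$ as in Lemma~\ref{lem:contract}, one has $h^0(\cF)\leq n\,\lambda_a(\cS)$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the $\F_p$-vector space of all $x\in\cF_0^j$ with $px=0$ and $t^jx=\varphi_jx$. Then $h^0(\cF)\leq n\dim_{\F_p}\Sigma$. The module $\cF_0^j/t^{a-j}\cF_0^a$ has length at most $\lambda_a(\cF)\leq\lambda_a(\cS)$. It thus suffices to show that the kernel $U$ of
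\[
\Sigma\otimes_{\F_p}k\longrightarrow\cF_0^j/t^{a-j}\cF_0^a
\]
is zero. Suppose that $\sum c_\nu x_\nu=t^{a-j}z$, with $c_\nu\in k$ and $x_\nu\in\Sigma$. Applying $\varphi_j$ and cancelling $t^j$ gives $\sum c_\nu^px_\nu=t^{a-j}\psi z$. So $U$ is stable under the Frobenius of $k$, and is therefore spanned by elements $x\in\Sigma$. For such an element $x=t^{a-j}z$, the same computation gives $z=\psi z$. Hence $z=0$.
\end{proof}

\section{The comparison with Galois cohomology}\label{sec:galois}

We now bring in the generic fibre, and derive the inequality on which Theorem~\ref{ThmB} rests. Put $V^q=H^q_\et(X_C,\Z/p^n(j))$, a finite $G_K$-module. Let $\cT^q\subset\cH^q$ and $\cF^q=\cH^q/\cT^q$ be as in Lemma~\ref{lem:torsion}.

\subsection{A map of spectral sequences}

Filtering each $M_l^a$ by its canonical truncations, we obtain from (P3) a first quadrant spectral sequence
\[
E_2^{\nu,q}=H^\nu(Z(\cH^q))\Longrightarrow H^{\nu+q}_{\mathrm{syn}}(\fX,\Z/p^n(j))\ .
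\]
By Proposition~\ref{prop:euler}, it is concentrated in the columns $\nu=0,1,2$.

\begin{proposition}\label{prop:ss}
There is a morphism from this spectral sequence to a spectral sequence
\[
\bar E_2^{\nu,q}=H^\nu(G_K,V^q)\Longrightarrow H^{\nu+q}_\et(X,\Z/p^n(j))
\]
which is $\gamma$ on abutments, and which kills the image of $H^\nu(Z(\cT^q))$ in $E_2^{\nu,q}$.
\end{proposition}

\begin{proof}
Let $Y_l=X_C\times G_K^l$ be the \v{C}ech nerve of $X_C\to X$. Let $\Spa(R,R^+)$ be an affinoid perfectoid space over $Y_l$ which lies over an affine open of $\fX$. The $l+1$ maps $\cO_C\to R^+$ give $l+1$ images of $[\pi^\flat]$, and thus a map of $\delta$-rings $A_l\to\bAinf(R^+)$. The target is perfect, so the prismatic cohomology of $R^+$ relative to it is the absolute one. This is $\bAinf(R^+)$, filtered by the powers of a generator $\xi$ of $\ker\theta$. By functoriality we get, for $a\geq0$, cosimplicial maps
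\[
M_l^a\to R\Gamma(Y_l,\xi^a\bAinf\{j\}/p^n)\to D_l:=R\Gamma(Y_l,W_n(\widehat\cO^\flat)(j))\ .
\]
The second map comes from the identification $\Ainf\{1\}=\mu^{-1}\Ainf(1)$ of \cite[Example 4.24]{BMS}. On $D_l$, the map $t$ becomes the identity and $\varphi_j$ becomes the Frobenius.

By Artin--Schreier--Witt theory and descent, the fibre of $1-\varphi$ on $\Tot D_\bullet$ is $R\Gamma_\et(X,\Z/p^n(j))$. The induced map from syntomic cohomology is $\gamma$. Indeed, both maps are determined by their values on perfectoid rings $R^+$ as above. There they are multiplicative, and are given by Kummer theory in weight one.

By the primitive comparison theorem, \cite[Theorem 5.1]{Sch1} (see also \cite[Theorem 5.7]{BMS}), the map $V^q\otimes\Ainf\to H^q(X_C,\bAinf(j)/p^n)$ is an almost isomorphism. So $H^q(D_l)$ is the module of continuous functions $G_K^l\to V^q\otimes W_n(C^\flat)$. On it, $1-\varphi$ is surjective, and its kernel consists of the continuous functions with values in $V^q$. Thus the canonical truncations of $D_l$ give a spectral sequence with the stated $E_2$-term, and a morphism to it.

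Finally, $H^q(D_l)$ has no $J$-torsion. The image of $H^q(M_l^b)$ in it consists of functions with values in $\xi^b\Lambda$, for a bounded subset $\Lambda\subset V^q\otimes W_n(C^\flat)$ independent of $b$. So the images of the groups $H^q(M_l^b)$ form a separated torsion-free quotient of $\cH^q_l$, and $\cT_l^q$ maps to $0$.
\end{proof}

\subsection{Growing the residue field}

We now let $K$ vary among the finite unramified extensions of the original field, keeping $\pi$ fixed. We write $O(1)$ for quantities which are bounded as $f\to\infty$. Such a base change preserves the regularity of $\fX$, and tensors each $M_l^a$ with the new ring of Witt vectors. So $e$, $\ell(V^q)$, $\kappa_a(\cH^q)$ and $\lambda_a(\cH^q)$ do not change.

The group $G_K$ has cohomological dimension $2$. By local duality and Tate's Euler characteristic formula, \cite[II.5]{Serre}, the groups $H^0(G_K,V^q)$ and $H^2(G_K,V^q)$ have order at most $\#V^q$, and $\log_p\#H^1(G_K,V^q)=ef\,\ell(V^q)+O(1)$. Hence
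\begin{equation}\label{eq:tate}
\log_p\#H^q_\et(X,\Z/p^n(j))=ef\,\ell(V^{q-1})+O(1)\ .
\end{equation}

\begin{proposition}\label{prop:key}
Let $i<j$. Then $\log_p\#E_\infty^{2,i-1}=O(1)$, and
\[
h^0(\cH^i)\leq f\big(\kappa_j(\cH^i)-\kappa_{j-1}(\cH^i)\big)+O(1)\ .
\]
\end{proposition}

\begin{proof}
Let $F^2\subset F^1$ and $\bar F^2\subset\bar F^1$ be the filtrations on the two abutments in degree $i+1$. Both spectral sequences have three columns. Thus $F^2=E_\infty^{2,i-1}$ and $F^1/F^2=E_2^{1,i}$, and likewise for $\bar F$. The group $\bar F^2$ is a quotient of $H^2(G_K,V^{i-1})$, so it has bounded order. By Theorem~\ref{thm:BM}, $\gamma$ is injective in degree $i+1$. Hence $F^2$ embeds into $\bar F^2$, which proves the first claim. Moreover, the kernel of $E_2^{1,i}\to\bar E_2^{1,i}$ embeds into $\bar F^2/F^2$. By Proposition~\ref{prop:ss}, this kernel contains the image of the last map in the exact sequence
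\[
H^0(Z(\cT^i))\to H^0(Z(\cH^i))\to H^0(Z(\cF^i))\to H^1(Z(\cT^i))\to H^1(Z(\cH^i))\ .
\]
By Lemma~\ref{lem:h0F}, $h^0(\cF^i)=O(1)$. It follows that $h^1(\cT^i)=O(1)$ and $h^0(\cH^i)\leq h^0(\cT^i)+O(1)$. Now Proposition~\ref{prop:euler}, applied to $\cT^i$, gives
\[
h^0(\cT^i)=h^1(\cT^i)-h^2(\cT^i)-f\tau(\cT^i)\leq-f\tau(\cT^i)+O(1)\ ,
\]
and we conclude by Lemma~\ref{lem:torsion}.
\end{proof}

\begin{theorem}\label{thm:morse}
For all $i<j$,
\[
e\,\sigma_i\big(R\Gamma_\et(X_C,\Z/p^n)\big)\leq\sigma_i\big(R\Gamma(\fX,L\Omega^{\leq j-1}_{\fX/\cO_K})/p^n\big)\ .
\]
\end{theorem}

\begin{proof}
We evaluate
\[
\Theta=\sum_{q\leq i}(-1)^{i-q}\log_p\#H^q_{\mathrm{syn}}(\fX,\Z/p^n(j))
\]
in two ways. By Theorem~\ref{thm:BM} and \eqref{eq:tate},
\[
\Theta=ef\,\sigma_i\big(R\Gamma_\et(X_C,\Z/p^n)\big)+O(1)\ .
\]
In the spectral sequence, the only differentials are the maps $d_2\colon E_2^{0,q}\to E_2^{2,q-1}$. Their contributions to $\Theta$ cancel, except for $q=i$, where the image has order $\#E_2^{2,i-1}/\#E_\infty^{2,i-1}$. Thus
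\begin{align*}
\Theta&=\sum_{\nu+q\leq i}(-1)^{i-\nu-q}h^\nu(\cH^q)-h^2(\cH^{i-1})+\log_p\#E_\infty^{2,i-1}\\
&=f\sum_{q<i}(-1)^{i-1-q}\tau(\cH^q)+h^0(\cH^i)+\log_p\#E_\infty^{2,i-1}\ ,
\end{align*}
by Proposition~\ref{prop:euler}. Apply Proposition~\ref{prop:key}, divide by $f$, and let $f\to\infty$. This gives
\[
e\,\sigma_i\big(R\Gamma_\et(X_C,\Z/p^n)\big)\leq\sum_{q<i}(-1)^{i-1-q}\tau(\cH^q)+\kappa_j(\cH^i)-\kappa_{j-1}(\cH^i)\ .
\]
The complex $Q^a$ of (P4) satisfies $\ell(H^q(Q^a))=\lambda_a(\cH^q)+\kappa_a(\cH^{q+1})$, so that
\[
\sigma_i(Q^a)=\sum_{q<i}(-1)^{i-1-q}\chi_a(\cH^q)+\kappa_a(\cH^i)\ .
\]
The right side of our inequality is therefore $\sigma_i(Q^j)-\sigma_i(Q^{j-1})$. The theorem follows from the triangle in (P4) and Lemma~\ref{lem:sigma} (i).
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We start with arbitrary models, for which only Lemma~\ref{lem:semicont} is needed.

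\begin{proof}[Proof of Theorem~\ref{ThmA}]
Let $M=R\Gamma(\fX,\Prism_{\fX/\gS})$ be the derived prismatic cohomology of $\fX$ over the prism $(\gS,(E))$. It is derived $(p,u)$-complete, and it commutes with completed base change along maps of bounded prisms, \cite[\S7.2]{BS}. It is bounded above by the Hodge--Tate comparison, since $\bigwedge^a\LL_{\fX/\cO_K}[-a]$ lies in degrees $\leq r$ for all $a$ wherever $\fX$ embeds into an affine space of dimension $r$. As $\fX$ is flat, $\varphi^*M_W$ is the derived crystalline cohomology of $\fX_k$.

Choose $c\geq1$ with $p^c\geq pe$, so that $u^{p^c}\in pS$. Consider the two maps of prisms $(\gS,(E))\to(S,(p))$ which are $\varphi^c$ on $W$ and send $u$ to $u^{p^c}$ and to $0$, respectively. They induce the same map $\cO_K\to S/p$. So the base changes of $M$ along both maps compute the prismatic cohomology over $S$ of the same $S/p$-scheme. This verifies the hypothesis of Lemma~\ref{lem:semicont}.

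It remains to show that $H^i_\et(X_C,\Z_p)\otimes_{\Z_p}W(C^\flat)$ is a direct summand of $H^i(M_C)$. Evaluation on perfectoid spaces over $X_C$ gives a Frobenius-equivariant map $M_C\to R\Gamma(X_{C,v},W(\widehat\cO^\flat))$. The \'etale comparison theorem, \cite[Theorem 9.1]{BS}, holds for arbitrary $p$-adic formal schemes. It says that this map induces an isomorphism from the derived Frobenius fixed points of $M_C$ to $R\Gamma_\et(X_C,\Z_p)$. Thus the natural map factors as
\[
R\Gamma_\et(X_C,\Z_p)\otimes_{\Z_p}W(C^\flat)\to M_C\to R\Gamma(X_{C,v},W(\widehat\cO^\flat))\ .
\]
For any proper rigid space over $C$, the groups $H^q_\et(X_C,\F_p)$ are finite, and $H^q_\et(X_C,\F_p)\otimes\cO_C/p\to H^q_\et(X_C,\cO^+/p)$ is an almost isomorphism, \cite[Theorem 3.17]{Sch2}. Hence the composite is a quasi-isomorphism, which gives the required splitting.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
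Put $P=R\Gamma(\fX,L\Omega^{\leq m}_{\fX/\cO_K})$, a perfect complex over $\cO_K$. We claim that for $i\leq m$ and $n\geq1$,
\begin{equation}\label{eq:morse}
e\,\sigma_i\big(R\Gamma_\et(X_C,\Z/p^n)\big)\leq\sigma_i(P/p^n)\ .
\end{equation}
If $k$ is finite, this is Theorem~\ref{thm:morse} with $j=m+1$.

Suppose instead that $\fX$ is the completion of a proper scheme $\mathcal X$, which is then regular and flat over $\cO_K$. We reduce to the case of finite $k$. We may assume that $k$ is algebraically closed, and that $\mathcal X$ has pure relative dimension $d$. By N\'eron desingularization, $W$ is a filtered colimit of smooth $\Z_p$-algebras. So we can find:
\begin{itemize}
\item a domain $B$, smooth over $\Z_p$, with a map $\beta\colon B\to W$;
\item a monic polynomial $E_B\in B[u]$ lifting $E$, congruent to $u^e$ modulo $p$, with constant term in $pB^\times$;
\item a proper flat local complete intersection $\mathcal X_B$ over the domain $\cO_B=B[u]/E_B$, smooth after inverting $p$, with fibre $\mathcal X$ at $\beta$.
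\end{itemize}
The complex $P_B=R\Gamma(\mathcal X_B,L\Omega^{\leq m}_{\mathcal X_B/\cO_B})$ is perfect and commutes with base change. After enlarging $B$, it is represented by a finite complex of finite free modules.

Fix $N\geq\max(n,2)$. For an algebraically closed field $k'$ of characteristic $p$ and a map $\beta'\colon B\to W(k')$, consider the following two conditions: the fibre of $\mathcal X_B$ at $\beta'$ is regular, and the cohomology groups of the fibre of $P_B/p^n$ at $\beta'$ have the same lengths as at $\beta$. Both depend only on $\beta'$ modulo $p^N$, and both are first-order conditions on its Witt coordinates. For the second, this is clear. The first says that the Zariski cotangent space has dimension $d+1$ at every $k'$-point $x$. This is a rank condition on the values and first derivatives, modulo $p^2$, of a set of local equations at a lift of $x$.

The conditions hold at $\beta$. By the completeness of the theory of algebraically closed fields of characteristic $p$, they hold at some point of $B$ with values in $W_N(\overline\F_p)$. As $B$ is smooth, this point lifts to a map $\beta'\colon B\to W(\F_{p^f})$ for some $f$. The fibre at $\beta'$ is a regular proper flat scheme over the integers of a finite extension of $\Q_p$ with ramification index $e$. Since $\Spec\cO_B[\frac1p]$ is connected, smooth proper base change shows that its geometric generic fibre has the same \'etale cohomology as $X_C$. So \eqref{eq:morse} at $\beta'$ gives \eqref{eq:morse} at $\beta$. This proves the claim.

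For $q<m$, we have $H^q(P)[\frac1p]=H^q_{\mathrm{dR}}(X)$. By the de~Rham comparison theorem, \cite{Sch1}, its dimension is the rank of $H^q_\et(X_C,\Z_p)$. Apply Lemma~\ref{lem:sigma} (ii) to both sides of \eqref{eq:morse}, over $\Z_p$ and over $\cO_K$. The rank terms cancel, and what remains is part (i).

Finally, let $i<m$. Adding \eqref{eq:morse} for $i$ and for $i+1$, with $n=1$, gives
\[
e\dim_{\F_p}H^i_\et(X_C,\F_p)\leq\ell(H^i(P/p))\leq e\dim_kH^i(P\otimes^{\LL}_{\cO_K}k)\ ,
\]
where the second inequality comes from the $\pi$-adic filtration of $\cO_K/p$. As $\fX$ is flat, $P\otimes^{\LL}_{\cO_K}k=R\Gamma(\fX_k,L\Omega^{\leq m}_{\fX_k/k})$. This proves the first inequality of part (ii). The second follows by taking $m=i+1$ and using the Hodge filtration.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKN} B.~Antieau, A.~Krause and T.~Nikolaus, \emph{Prismatic cohomology relative to $\delta$-rings}, arXiv preprint, 2023.

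\bibitem{AMMN} B.~Antieau, A.~Mathew, M.~Morrow and T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. 171 (2022).

\bibitem{BhdR} B.~Bhatt, \emph{$p$-adic derived de Rham cohomology}, arXiv:1204.6560.

\bibitem{BhTors} B.~Bhatt, \emph{Torsion in the crystalline cohomology of singular varieties}, Doc. Math. 19 (2014), 673--687.

\bibitem{BhGauges} B.~Bhatt, \emph{Prismatic $F$-gauges}, lecture notes, Princeton, 2022.

\bibitem{BL} B.~Bhatt and J.~Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.

\bibitem{BM} B.~Bhatt and A.~Mathew, \emph{Syntomic complexes and $p$-adic \'etale Tate twists}, Forum Math. Pi 11 (2023).

\bibitem{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem{BS} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).

\bibitem{CK} K.~\v{C}esnavi\v{c}ius and T.~Koshikawa, \emph{The $A_{\mathrm{inf}}$-cohomology in the semistable case}, Compos. Math. 155 (2019).

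\bibitem{CP} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019).

\bibitem{DY} H.~Diao and Z.~Yao, \emph{Logarithmic $A_{\mathrm{inf}}$-cohomology}, arXiv:2402.15154.

\bibitem{GKP} H.~Guo, D.~Kubrak and A.~Prikhodko, \emph{Rational $p$-adic Hodge theory for $d$-de Rham-proper stacks}, arXiv preprint, 2022.

\bibitem{KY} T.~Koshikawa and Z.~Yao, \emph{Logarithmic prismatic cohomology II}, arXiv preprint, 2023.

\bibitem{KP} D.~Kubrak and A.~Prikhodko, \emph{$p$-adic Hodge theory for Artin stacks}, arXiv:2105.05319.

\bibitem{LW} R.~Liu and G.~Wang, \emph{Topological cyclic homology of local fields}, Invent. Math. 230 (2022).

\bibitem{Sch1} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).

\bibitem{Sch2} P.~Scholze, \emph{Perfectoid spaces: a survey}, in Current Developments in Mathematics 2012, International Press, 2013.

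\bibitem{Serre} J.-P.~Serre, \emph{Galois cohomology}, Springer, 1997.

\end{thebibliography}

\end{document}
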